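\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\les}{\lessapprox}\newcommand{\de}{\delta}\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\supp}{\operatorname{supp}}
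\newcommand{\dimh}{\dim_{\mathrm H}}\newcommand{\BA}{\mathrm{BA}}

\begin{document}
\title[Bounded partial quotients in the Cantor set]{The exact dimension of bounded partial quotients in the Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC$ be the middle-third Cantor set and let $F_N$ be the set of continued fractions with partial quotients at most $N$. We prove that $\dimh(\cC\cap F_N)=\dimh\cC+\dimh F_N-1$ for every $N\ge8$, confirming in this range a prediction of Broderick, Fishman and Simmons. In fact, every affine copy of $F_N$ meets $\cC$ either in a finite set or in a set of exactly this dimension. The same holds for any self-similar Cantor set once $N$ is large. The proof is driven by the Demeter--O'Regan incidence estimate for quasi-product sets.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$ for a constant $C$ independent of the scale under discussion, and $X\sim Y$ if also $Y\lesssim X$. When the scale is $\de$, the notation $X\les Y$ allows an extra factor $C_\upsilon\de^{-\upsilon}$, with $\upsilon>0$ arbitrary. Both $\log$ and the Shannon entropy $H$ are taken in base 2.

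For a finite measure $\mu$ on $\R$ put $\widehat\mu(t)=\int e^{itx}d\mu(x)$, and let $Q(\mu,r)$ be the largest mass of a closed interval of length $r$. The same notation is used for a random variable in place of its law. A collection of $\de$-separated points, or of $\de$-squares, is a \emph{$(\de,s,K)$-KT set} if each ball of radius $r\ge\de$ contains at most $K(r/\de)^s$ of its members.

\begin{definition}
A \emph{self-similar Cantor set} is the attractor $A\supset\{0,1\}$ of two or more (finitely many) contracting similarities $\phi_i:[0,1]\to[0,1]$ with disjoint images. We write $r_0$ for the smallest contraction ratio.
\end{definition}

\subsection{Bounded partial quotients in the Cantor set}
Let $F_N$ consist of the irrationals in $(0,1)$ with all partial quotients at most $N$, and let $\cC$ be the middle-third Cantor set. The union of the sets $\cC\cap F_N$ has the same dimension as $\cC$ \cite{KW,KTV}, although it is null for the Cantor measure \cite{EFS}. The size of an individual set $\cC\cap F_N$ is a finer question. Broderick, Fishman and Simmons \cite[Section 2]{BFS} proposed that the two restrictions should act independently, so that codimensions add. This amounts to the following.

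\begin{conj}\label{conj}
For each $N\ge2$,
\begin{equation}\label{eq.main}
\dimh(\cC\cap F_N)=\frac{\log2}{\log3}+\dimh F_N-1.
\end{equation}
\end{conj}

They tested the case $N=2$ numerically. Using variants of Schmidt's game, they proved that $\cC\cap F_{19}\neq\emptyset$ and that $\dimh(\cC\cap F_N)\ge\dimh\cC-O(N^{-\dimh\cC})$. We are not aware of any $N\ge2$ for which the dimension was known. Here is our main result.

\begin{theorem}\label{thm.cantor}
Formula \eqref{eq.main} holds for every $N\ge8$.
\end{theorem}

We do not settle the six cases $2\le N\le7$. The restriction comes only from the elementary Lemma \ref{lem.gap}.

\subsection{Arbitrary positions}
Theorem \ref{thm.cantor} is an instance of a dichotomy with no exceptional parameters.

\begin{theorem}\label{thm.general}
Let $A$ be a self-similar Cantor set and $N\ge5r_0^{-2}$, or let $A=\cC$ and $N\ge8$. For every non-constant affine map $g$, the set $A\cap g(F_N)$ is either finite, or has Hausdorff and box dimension
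$$\dimh A+\dimh F_N-1>0.$$
\end{theorem}

The content of this theorem lies in the lower bound. Upper bounds valid for every position are the subject of Furstenberg's intersection conjecture \cite{Fu}, proved for two multiplicatively independent bases by Shmerkin \cite{Sh} and Wu \cite{Wu}; see also \cite{Au,SU}. The matching lower bounds supplied by Marstrand's slicing theorem, or by the work of Moreira and Yoccoz \cite{MY}, concern typical positions or generic sets, and say nothing about a prescribed pair. Thickness arguments \cite{Ne,HKY} and games do apply to a prescribed pair, but do not produce the exact exponent. The nonlinearity of $F_N$ is important here. Indeed, $\dimh(\cC\cap(\cC+t))=\frac13\dimh\cC<2\dimh\cC-1$ for almost every $t\in[-1,1]$ \cite{Ha}.

Let $\BA(\e)$ be the set of $x$ with $|x-a/q|>\e q^{-2}$ for all rationals $a/q$. For Ahlfors regular $A$, it is shown in \cite{BFS} that intersecting with $\BA(\e)$ costs $O(\e^{\dimh A})$ in dimension, whereas independence predicts a loss linear in $\e$. We have $[0,1]\cap\BA(\frac1{N+1})\subset F_N\subset\BA(\frac1{N+2})$, and Hensley \cite{He} proved that $\dimh F_N=1-\frac6{\pi^2N}+O(\frac{\log N}{N^2})$. Theorem \ref{thm.general} and Lemma \ref{lem.gap} therefore give the predicted expansion for self-similar sets.

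\begin{corollary}
For every self-similar Cantor set $A$, as $\e\to0$,
$$\dimh(A\cap\BA(\e))=\dimh A-\frac{6}{\pi^2}\e+O\Big(\e^2\log\frac1\e\Big).$$
\end{corollary}

\subsection{The role of incidence estimates}
Demeter and O'Regan, building on \cite{WW}, showed that product structure in a family of tubes forces incidence bounds of Szemer\'edi--Trotter strength, with no two-ends hypothesis on the shading. We use the following special case of \cite[Theorem 1.3]{DO}.

\begin{theorem}[\cite{DO}]\label{thm.DO}
Let $0<c<1$, $\sigma=\min\{2c,2-2c\}$ and $K_1,K_2,K_3\ge1$. For $i=1,2$ let $E_i\subset[-1,1]$ be a $(\de,c,K_i)$-KT set. Let $\T$ consist of the $\de$-tubes around the lines with intercept in $E_1$ and slope in $E_2$, inside a fixed bounded region. For each $T\in\T$ let $Y(T)$ be a $(\de,\sigma,K_3)$-KT set of grid $\de$-squares meeting $T$, and put $Y(\T)=\bigcup_TY(T)$. Then
$$\sum_{T\in\T}\#Y(T)\les K_3^{1/3}(K_1K_2)^{2/3}(\de^{-2c}\#\T)^{1/3}(\#Y(\T))^{2/3}.$$
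\end{theorem}

As we zoom in on a point of $A\cap g(F_N)$, we see copies of the two sets with a changing relative slope and translation. In Section \ref{sec.slopes} we show that the slopes have full dimension. If they had dimension $c<1$, their Cartesian square would be a quasi-product family of tubes, and Theorem \ref{thm.DO} would improve $c$. Section \ref{sec.entropy} turns this into an entropy inequality, valid for every random way of zooming in that keeps branching.

The lower bound comes from applying that inequality to a process whose next $m$ binary scales are decided using only $m$ digits of the current position. For such a process, the inequality forces the translation to have entropy $m-O(1)$ at resolution $2^{-m}$, whatever the starting point. The process must then spend most of its time at Lebesgue typical positions, where it has the expected number of choices. This is carried out in Sections \ref{sec.typical} and \ref{sec.proof}.

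\section{Auxiliary results}

\subsection{Configurations}
Fix a self-similar Cantor set $A$ and $N\ge2$. Write
$$B=F_N,\quad d_A=\dimh A,\quad d_B=\dimh B,\quad d=d_A+d_B-1.$$
The set $B$ is the attractor of the maps $\psi_a(y)=1/(a+y)$, $1\le a\le N$. For words $U$ and $V$ in the two alphabets, let $\phi_U,\psi_V$ be the corresponding compositions, and put $r_U=|\phi_U'|$, $\ell_V=|\psi_V'(0)|$. We call $\phi_U([0,1])$ a \emph{basic interval}, and call two words $U$ \emph{disjoint} if their basic intervals are. Let $\cU(\de)$ be the set of minimal words with $r_U\le\de$.

It is standard (see \cite{Fa}) that $d_A,d_B$ are also box dimensions. Thus there are $\les\de^{-d_A}$ words with $r_U\sim\de$, and $\les\de^{-d_B}$ with $\ell_V\sim\de$. The natural self-similar measure $\mu$ on $A$ satisfies $Q(\mu,r)\lesssim r^{d_A}$.

\begin{definition}
A \emph{configuration} is a map on $[0,1]$ of the form
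$$g(y)=\alpha+\frac{\beta y}{1+py},\qquad(\alpha,\beta,p)\in\cG:=\R\times(\R\setminus\{0\})\times[0,1].$$
We identify $g$ with $(\alpha,\beta,p)$. A \emph{move} is a pair of words $W=(U,V)$, and it sends $g$ to $g_W=\phi_U^{-1}\circ g\circ\psi_V$.
\end{definition}

Note that $\phi_U(A\cap g_W(B))\subset A\cap g(B)$. A direct computation shows that $g_W$ is a configuration, with
\begin{equation}\label{eq.move}
\alpha_W=\phi_U^{-1}(g(\psi_V(0))),\qquad\beta_W=\frac{\beta\,\psi_V'(0)}{(1+p\psi_V(0))^2\,\phi_U'},\qquad p_W=\psi_{\overline V}(p).
\end{equation}
Here $\overline V$ is $V$ read backwards. We record three facts.
\begin{enumerate}
\item[(F1)] For each configuration, $\ln|g'(y)|=\ln|\beta|-2\ln(1+py)$ is $2$-Lipschitz. Since $\psi_V$ is a configuration, $|\psi_V'|\sim\ell_V$ on $[0,1]$. Also $\ell_{\overline V}=\ell_V$, by the symmetry of continuants.
\item[(F2)] The intervals $\psi_V([0,1])$ are nested or have disjoint interiors, and shrink exponentially along nested chains. So an interval of length $\de$ meets $O(1)$ of those with length $\sim\de$, and $O(\log\frac1\de)$ of those with length $\gtrsim\de$. The same holds for basic intervals.
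\item[(F3)] If $g$ and $g_W$ lie in a fixed compact subset of $\cG$, then $\ell_V\sim r_U$ and $|\phi_U(0)-g(\psi_V(0))|\lesssim r_U$. Hence, given $g$, each of $U,V$ determines the other up to $O(1)$ choices.
\end{enumerate}

\subsection{Concentration estimates}
We use Esseen's inequality and its converse:
\begin{equation}\label{eq.esseen}
Q(\lambda,r)\lesssim r\int_{|t|\le1/r}|\widehat\lambda|,\qquad\qquad r\int_{|t|\le1/r}\widehat\lambda\lesssim\lambda([-r,r])\ \text{ if }\widehat\lambda\ge0.
\end{equation}
For a probability measure $\lambda$ on $[0,1]$ and $T\ge1$ we also have
\begin{equation}\label{eq.local}
\sum_{|i|\le T}\sup_{[i,i+1]}|\widehat\lambda|^2\lesssim T\,Q(\lambda,1/T).
\end{equation}
To see this, bound each supremum by the integral of $|\widehat\lambda|^2+|\widehat\lambda'|^2$, and apply \eqref{eq.esseen} to the autocorrelations of $d\lambda$ and $x\,d\lambda$.

The next lemma is the form in which Theorem \ref{thm.DO} enters. Note that $\theta$ is only constrained at one scale.

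\begin{lemma}\label{lem.energy}
Let $0<c<1$, $K\ge1$ and $\kappa\ge\de$. Let $\nu,\theta$ be measures on $[-1,1]$ of mass at most $1$, with $Q(\nu,r)\le Kr^c$ for $\de\le r\le1$, and $Q(\theta,\de)\le\kappa$. Then
$$(\nu^4\times\theta)\{|\rho_1-\rho_2+b(\rho_3-\rho_4)|\le\de\}\les K^2\de^c\kappa^{\min\{c,1-c\}}.$$
\end{lemma}
\begin{proof}
Round both measures to $\de\Z$, and discard atoms of mass below $\de^{10}$. For $b,u\in\de\Z$ let $f(b,u)=\nu^2\{|\rho+b\rho'-u|\le\de\}$. Up to $O(\de^9)$, the left side is $\lesssim\sum_{b,u}\theta(b)f(b,u)^2$. Since $\sum_uf(b,u)\lesssim1$, by Cauchy--Schwarz it suffices to prove
\begin{equation}\label{eq.cubes}
\sum_{b,u}\theta(b)f(b,u)^3\les K^4\de^{2c}\kappa^\sigma,\qquad\sigma=\min\{2c,2-2c\}.
\end{equation}

By dyadic decomposition, we may restrict $\rho,\rho',b$ to sets $E_1,E_2,E_3$ on which the atoms have masses $\sim w_1,w_2,w_3$. Then $\#E_i\lesssim w_i^{-1}$ and $w_3\lesssim\kappa$. For $i=1,2$, the set $E_i$ is $(\de,c,K_i)$-KT with $K_i\sim K\de^c/w_i$.

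Let $P_n$ be the set of $(b,u)\in E_3\times\de\Z$ such that $|\rho+b\rho'-u|\le\de$ for $\sim n$ pairs $(\rho,\rho')\in E_1\times E_2$. Shade the tube of $(\rho,\rho')$ by the squares at the corresponding points of $P_n$. Each shading has $O(w_3^{-1})$ squares, and $\min\{w_3^{-1},r/\de\}\le w_3^{\sigma-1}(r/\de)^\sigma$. So Theorem \ref{thm.DO} applies with $K_3\sim w_3^{\sigma-1}$, and gives
$$n^3\#P_n\les w_3^{\sigma-1}(K_1K_2)^2\de^{-2c}(w_1w_2)^{-1}\sim K^4\de^{2c}w_3^{\sigma-1}(w_1w_2)^{-3}.$$
Multiplying by $w_3(w_1w_2)^3$ and summing over dyadic $n$ proves \eqref{eq.cubes}.
\end{proof}

\section{Estimates for the concentration of slopes}\label{sec.slopes}

\begin{definition}
Let $0<\Delta<1/2$. A \emph{$(\Delta,s,k)$-sum} is a random variable
$$S=\ln|(g\circ\psi_{V_1\cdots V_k})'(y)|+u_1+\dots+u_k.$$
Here $g\in\cG$ and $y\in[0,1]$ are fixed, the pairs $(V_i,u_i)$ are independent, $u_i$ is real, and $V_i$ is a word satisfying
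$$\Delta^{1+1/k}\le|\psi_{V_i}'|\le\Delta\ \text{ on }[0,1],\qquad\max_V\PP(V_i=V)\le\Delta^s.$$
\end{definition}

A concatenation of $i\le k$ such words has derivative between $\Delta^{i+1}$ and $\Delta^i$. Conditioning on the last $k-k'$ pairs produces a $(\Delta,s,k')$-sum. Thus any uniform bound on $Q(S,r)$ persists when $k$ is increased.

\begin{theorem}\label{thm.flat}
Let $0<s<1$ and $\e>0$. For each sufficiently large integer $j$ there is $k$ such that all $(\Delta,s,k)$-sums satisfy
$$Q(S,\Delta^j)\lesssim\Delta^{(1-\e)j}.$$
The implicit constant is independent of $\Delta$ and $S$.
\end{theorem}

The use of Cauchy--Schwarz and linearization in Step 1 below goes back to Bourgain and Dyatlov \cite{BD}. Iterating an energy gain is in the spirit of \cite{Bo}.

\begin{proof}
Let $a(j)$ be the supremum of those $a\le j$ such that, for some $k$, all $(\Delta,s,k)$-sums satisfy $Q(S,\Delta^j)\lesssim\Delta^a$. This is nonnegative and nondecreasing in $j$. We must show that $c:=\liminf a(j)/j$ equals $1$. Let
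$$c'=s,\qquad\text{or}\qquad c'=c_0+s\min\{c_0,1-c_0\}\ \text{ for some }0<c_0<c.$$
We claim that there is $C$ such that, for all $m\ge10$ and $L\ge L_0(m)$,
\begin{equation}\label{eq.rec}
a(L+m)\ge a(L)+c'm-C.
\end{equation}
Iterating \eqref{eq.rec} and letting $m\to\infty$ gives $c\ge c'$. The first choice of $c'$ shows that $c>0$. The second, with $c_0\to c$, then forces $c=1$.

Write $\de=\Delta^m$. Below, implicit constants may depend on $m$ and $L$, but exponents called $C$ do not.
\medskip

Step 1. (Linearization) Consider a sum $S$ with $1+L+m$ words. Call the first word $X$, the concatenation of the next $L$ words $M$, and that of the last $m$ words $Z$. Let $p_X=\psi_{\overline X}(p)$ and $z=\psi_Z(y)$. By (F2), applied one word at a time,
\begin{equation}\label{eq.nonconc}
Q(p_X,\Delta^2)\les\Delta^s,\qquad Q(z,\Delta^i)\les\Delta^{s(i-1)}\quad(2\le i\le m).
\end{equation}

Condition on the middle $L$ pairs. By (F1), $S$ is the sum of $-2\ln(1+p_X\psi_M(z))$, a function of the first pair, and a function of the last $m$ pairs. Let $\tilde p_X,\tilde z$ be independent copies of $p_X,z$, and put $D(w)=2\ln(1+\tilde p_Xw)-2\ln(1+p_Xw)$. Two applications of Cauchy--Schwarz remove the two functions. Averaging over $M$ by Jensen's inequality, we get
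$$|\E e^{itS}|^4\le\E\exp\big(it[D(\psi_M(z))-D(\psi_M(\tilde z))]\big).$$

Split $M=M_1M_0M_2$, with $2m$ words in each of $M_1,M_2$. Define
\begin{align*}
\rho&=\Delta^{2m-L}\psi_{M_1M_0}'(\psi_{M_2}(0)),\\
b&=\Delta^{-2m}D'(\psi_{M_1}(0))\,(\psi_{M_2}(z)-\psi_{M_2}(\tilde z)).
\end{align*}
By the mean value theorem and (F1), the expression in square brackets is $\Delta^L(\rho b+O(\de^2))$. We have $\Delta\le|\rho|\le1$ and $|D'|\sim|p_X-\tilde p_X|$.

Let $\Omega$ be the event that $|p_X-\tilde p_X|\ge\Delta^2$ and $|z-\tilde z|\ge\Delta^2$. Its complement has probability $\les\Delta^s$, and $\Delta^5\lesssim|b|\lesssim1$ on $\Omega$. Let $\zeta$ be the law of $\rho b$ restricted to $\Omega$. We conclude that
\begin{equation}\label{eq.zeta}
|\E e^{itS}|^4\les|\widehat\zeta(\Delta^Lt)|+\Delta^s,\qquad|t|\le\Delta^{-L-m}.
\end{equation}
\medskip

Step 2. (The incidence gain) Let $\lambda$ be the positive measure with $\widehat\lambda=|\widehat\zeta|^4$. It has bounded support. We show that
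\begin{equation}\label{eq.gain}
Q(\lambda,\de)\les\Delta^{-C}\de^{c'}.
\end{equation}
Given $M_1,M_2$, the variable $\rho$ is independent of $(b,\Omega)$. Let $\nu$ be its conditional law, and $\theta$ the conditional law of $b$ restricted to $\Omega$. On $\Omega$ we have $|\partial b/\partial z|\gtrsim\Delta^3$, so \eqref{eq.nonconc} gives $Q(\theta,\de)\les\Delta^{-4}\de^s$. Hence $Q(\lambda,\de)\le Q(\zeta,\de)\les\Delta^{-5}\de^s$. This settles the case $c'=s$.

In the other case, fix $C_0$ with $a(i)>c_0i-C_0$ for all $i\ge0$. Given $M_1,M_2$, the variable $\ln|\rho|$ is a $(\Delta,s,L-4m)$-sum. So if $L$ is large in terms of $m$,
$$Q(\nu,r)\lesssim\Delta^{-C_0-2}r^{c_0},\qquad\de\le r\le1.$$
Jensen's inequality gives $|\widehat\zeta(\xi)|^4\le\E\big(\int|\widehat\nu(\xi b)|^2d\theta(b)\big)^2$. By both parts of \eqref{eq.esseen},
$$Q(\lambda,\de)\lesssim\E\,(\nu^4\times\theta^2)\{|b(\rho_1-\rho_2)+b'(\rho_3-\rho_4)|\le\de\}.$$
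By symmetry we may assume $|b'|\le|b|$. Fix $b$ and divide by it. Lemma \ref{lem.energy} applies to $\nu$ and the law of $b'/b$, at a scale $\sim\Delta^{-5}\de$ and with $\kappa\les\Delta^{-9}\de^s$. This proves \eqref{eq.gain}.
\medskip

Step 3. (Combining scales) Fix an integer $q\ge16+4(L+m)/s$. Take a sum $S$ with many words, and divide these into $q+2$ groups, each followed by a separator of at least $L+m$ words. The first two groups are long enough for the bound $Q(\cdot,\Delta^L)\lesssim\Delta^{a(L)-1}$ to apply. Each of the others has $1+L+m$ words.

Condition on the separators. By the chain rule and (F1),
$$S=S_1+\dots+S_{q+2}+\text{const}+O(\Delta^{L+m}),$$
where the $S_i$ are independent sums built from the groups. In $S_i$, the role of $g$ is played by the map of the preceding separator (by $g$ itself if $i=1$). The role of $y$ is played by the image of $0$ under the map of the following separator.

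By \eqref{eq.esseen} and the arithmetic-geometric mean inequality,
$$Q(S,\Delta^{L+m})\lesssim\max_{i\le2<i'}\Delta^{L+m}\int_{|t|\le\Delta^{-L-m}}|\E e^{itS_i}|^2|\E e^{itS_{i'}}|^q\,dt.$$
By \eqref{eq.zeta}, $|\E e^{itS_{i'}}|^q\les\widehat\lambda(\Delta^Lt)+\Delta^{L+m}$. Now $|\E e^{itS_i}|^2\widehat\lambda(\Delta^Lt)$ is the nonnegative Fourier transform of the distribution of $S_i-\tilde S_i+\Delta^Lw$, where $\tilde S_i$ is an independent copy and $w$ is distributed according to $\lambda$. For this quantity to be at most $\Delta^{L+m}$ in size, we need $|S_i-\tilde S_i|\lesssim\Delta^L$, and then $w$ is confined to an interval of length $2\de$. Therefore \eqref{eq.esseen} and \eqref{eq.gain} give
$$Q(S,\Delta^{L+m})\les\Delta^{a(L)-1}\Delta^{c'm-C}+\Delta^{L+m}.$$
Since $a(L)\le L$ and $c'\le1$, this proves \eqref{eq.rec}.
\end{proof}

\section{An entropy inequality}\label{sec.entropy}

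\subsection{Stationary paths}
\begin{definition}
A \emph{stationary path} is a stationary process $(g_i,W_i)_{i\in\Z}$ such that $g_i=(\alpha_i,\beta_i,p_i)$ stays in a compact subset of $\cG$, the move $W_i=(U_i,V_i)$ takes finitely many values, and $g_{i+1}=(g_i)_{W_i}$.

Let $\cF_i$ be generated by $g_i$ and $(W_l)_{l<i}$, and put $\chi=\E\log(1/r_{U_0})$. The path \emph{branches} if, with positive probability, the law of $U_0$ given $\cF_0$ charges two disjoint words.
\end{definition}

Moves act injectively. So $\cF_i$ records all $g_l$ with $l\le i$, and $\cF_{i+1}$ is generated by $\cF_i$ and $W_i$.

\begin{theorem}\label{thm.entropy}
Every ergodic stationary path that branches satisfies
\begin{equation}\label{eq.entropy}
H(W_0\mid\beta_0,p_0)\ge H(W_0\mid\cF_0)+\chi.
\end{equation}
\end{theorem}

\begin{remark}\label{rem.erg}
Invariant events belong to $\cF_0$ up to null sets. Hence passing to ergodic components does not change the law of $W_0$ given $\cF_0$. The right side of \eqref{eq.entropy} is thus the average of its values on the components, while the left side is at least the corresponding average. So ergodicity is not needed if the branching condition holds with probability one.
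\end{remark}

The last step of the proof rests on Furstenberg's observation \cite{Fu} that two points of a slice determine its slope; compare \cite{Au}.

\begin{proof}[Proof of Theorem \ref{thm.entropy}]
Let $\tau=H(W_0\mid\cF_0)$, and let $h$ be the entropy rate of $(W_i)$. Write $W_{[0,n)}=(W_0,\dots,W_{n-1})$. Branching implies $\chi>0$. By (F3) and the ergodic theorem, almost surely
\begin{equation}\label{eq.size}
\ell_{V_0\cdots V_{n-1}}\sim r_{U_0\cdots U_{n-1}}=2^{-n\chi+o(n)},
\end{equation}
and likewise in negative time. So the future words code points $x\in A$ and $y\in B$, with $x=g_0(y)$. The past words determine $p_0$, by \eqref{eq.move}.
\medskip

Step 1. (The slope does not help to predict the future) Let $\cW$ be generated by $(W_i)_{i<0}$, and $\cP$ by $\cW$ and $\beta_0$. We claim that
\begin{equation}\label{eq.nopredict}
H(W_{[0,n)}\mid\cP)=nh.
\end{equation}
Let $[\beta]_l$ be the dyadic interval of length $2^{-l}$ containing $\beta$. For $i\ge0$, the ratio $\beta_i/\beta_0$ is bounded and is determined by the moves before time $i$. Given these moves, $[\beta_0]_l$ determines $[\beta_i]_l$ up to $O(1)$ choices. The chain rule and stationarity give
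$$qnh=H(W_{[0,qn)}\mid\cW)\le H([\beta_0]_l)+q\big(H(W_{[0,n)}\mid\cW,[\beta_0]_l)+O(1)\big).$$
Letting $q\to\infty$ and then $l\to\infty$, we find $H(W_{[0,n)}\mid\cP)\ge nh-O(1)$. The left side equals $nH(W_0\mid\cP)\le nh$, and \eqref{eq.nopredict} follows.

In particular $H(W_0\mid\beta_0,p_0)\ge h$. It remains to show that $h\ge\tau+\chi$.
\medskip

Step 2. (Consequences of branching) Let $\e_i$ be the maximum, over pairs of disjoint words $U,U'$, of
$$\min\{\PP(U_i=U\mid\cF_i),\ \PP(U_i=U'\mid\cF_i)\}.$$
Put $s_0=\frac12\E\e_0>0$. Then $\sum_{i<n}\e_i\ge s_0n$ with probability $1-o(1)$.

Fix an infinite word. The indicator that $U_0\cdots U_{n-1}$ is a prefix of it, multiplied by $\exp(\sum_{i<n}\e_i)$, is a supermartingale. So, given $\cF_0$, the probability that it is a prefix and that $\sum_{i<n}\e_i\ge s_0n$ is at most $e^{-s_0n}$. This has two consequences. First, the law of $x$ given $\cF_0$ has no atoms, and hence neither does that of $y$. Second, by (F3), for any sets $\cV_n$ of at most $2^{s_0n}$ words,
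\begin{equation}\label{eq.light}
\PP(V_0\cdots V_{n-1}\in\cV_n)\to0.
\end{equation}
\medskip

Step 3. (The slope has full entropy) Fix $0<s<\min\{1,s_0/\chi\}$ and a small $\e>0$. Take $j$ and $k\ge1/\e$ from Theorem \ref{thm.flat}. Let $n\to\infty$ and put
$$\Delta=2^{-n\chi(1-\frac1{2k})},\qquad l=\lfloor j\log(1/\Delta)\rfloor,\qquad\bW_i=W_{[(i-1)n,in)}.$$
Call a value of the block $\bW_i$ \emph{typical} if its concatenated word $V$ has probability at most $2^{-s_0n}$, and satisfies $\Delta^{1+1/k}\le|\psi_V'|\le\Delta$. By \eqref{eq.size} and \eqref{eq.light}, a block is typical with probability $1-o(1)$.

Let $\PP^*$ be the measure under which $\cP,\bW_1,\dots,\bW_{k+j}$ keep their marginal laws but are independent. By \eqref{eq.nopredict}, the relative entropy of their true joint law with respect to $\PP^*$ is $(k+j)(H(\bW_1)-nh)=o(n)$. It follows that, for each event $E$ determined by them,
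\begin{equation}\label{eq.transfer}
\PP(E)\log\frac1{\PP^*(E)}\le o(n).
\end{equation}

Let $\beta^*=\beta_{(k+j)n}$, viewed through \eqref{eq.move} as a function of these data. Let $\bW^*$ denote the last $j$ blocks. Under $\PP^*$, condition on $\cP$, on $\bW^*$, and on the first $k$ blocks being typical. Then $\ln|\beta^*|$ is a $(\Delta,s,k)$-sum, the terms $u_i$ coming from the derivatives of the maps $\phi_U$.

Let $\Lambda(\bW^*)$ be the set of values of $[\beta^*]_l$ whose $\PP$-probability given $\bW^*$ exceeds $2^{-(1-2\e)l}$. There are at most $2^{(1-2\e)l}$ of them. By Theorem \ref{thm.flat}, the event that the first $k$ blocks are typical and $[\beta^*]_l\in\Lambda(\bW^*)$ has $\PP^*$-probability $\lesssim2^{-\e l}$. So \eqref{eq.transfer} gives $\PP([\beta^*]_l\in\Lambda(\bW^*))\to0$. Shifting time and writing $\bW^-=W_{[-jn,0)}$, we obtain
\begin{equation}\label{eq.slope}
H([\beta_0]_l\mid\bW^-)\ge(1-2\e)l-o(n).
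\end{equation}
\medskip

Step 4. (Two points determine the slope) Take two copies of the future which are independent given $\cF_0$. Let $\bW^+,\tilde\bW^+$ be their first $jn$ moves, and $(x,y),(\tilde x,\tilde y)$ the points they code. We have $H(\tilde\bW^+\mid\cF_0,\bW^+)=jn\tau$. Together with \eqref{eq.nopredict} and \eqref{eq.slope}, this gives
\begin{equation}\label{eq.three}
H([\beta_0]_l,\bW^+,\tilde\bW^+\mid\bW^-)\ge(1-2\e)l+jnh+jn\tau-o(n).
\end{equation}

With probability $1-o(1)$, the blocks $\bW^-,\bW^+,\tilde\bW^+$ determine $p_0,x,y,\tilde x,\tilde y$ up to $O(2^{-l})$, by \eqref{eq.size}. Also $|y-\tilde y|\ge1/n$ with probability $1-o(1)$, by Step 2. Since
$$x-\tilde x=\frac{\beta_0(y-\tilde y)}{(1+p_0y)(1+p_0\tilde y)},$$
the three blocks then determine $[\beta_0]_l$ up to $O(n)$ choices. By Fano's inequality, the left side of \eqref{eq.three} is at most $2H(\bW^+)+o(n)=2jnh+o(n)$. Therefore $h\ge\tau+(1-2\e)(1-\e)\chi$, and we let $\e\to0$.
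\end{proof}

\subsection{The upper bound}
We need the easier half of Theorem \ref{thm.general} in a uniform form.

\begin{proposition}\label{prop.upper}
Let $d^+=\max\{d,0\}$. Each $\de$-separated subset of $\{x\in A:\dist(x,g(B))\le\de\}$ has $\les\de^{-d^+}$ points, uniformly over configurations $g$ with $|\beta|\sim1$.
\end{proposition}
\begin{proof}
Otherwise there are $\e>0$ and a sequence of such sets, with $\de\to0$, having at least $\de^{-d^+-\e}$ points. Choose $x$ uniformly from one of them, and pick $y=y(x)\in B$ with $|x-g(y)|\le\de$.

Fix a large $m$, and cut the code of $x$ into words $U_0,U_1,\ldots\in\cU(2^{-m})$. Let $V_0\cdots V_i$ be the shortest prefix of the code of $y$ with $\ell_{V_0\cdots V_i}\le r_{U_0\cdots U_i}$. Put $C_1=\log(1/r_0)$ and $n=\lfloor\log(1/\de)/(m+C_1)\rfloor$. The configurations $g_0=g,g_1,\dots,g_n$ produced by these moves lie in a compact set independent of $m$ and $\de$. The first $n$ moves determine $x$ up to $O(2^{-nm}/\de)$ choices. So, as $\de\to0$,
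$$\frac1n\sum_{i<n}H(W_i\mid W_{[0,i)})\ge(d^++\e)m-C_1-o(1).$$

Shift by a uniformly random time in $[0,n)$ and pass to a weak limit. This is a stationary path. The conditional entropy of a finite-valued variable is concave and upper semicontinuous in the joint law, so the path satisfies
$$H(W_0\mid\cF_0)\ge(d^++\e)m-C_1.$$
By Remark \ref{rem.erg} we may take it to be ergodic. If $m$ is large, (F3) gives $H(U_0\mid\cF_0)>0$. Distinct words in $\cU(2^{-m})$ are disjoint, so the path branches. As $\chi\ge m$, Theorem \ref{thm.entropy} gives $H(W_0)\ge(1+d^++\e)m-C_1$. But $W_0$ takes at most $2^{(d_A+d_B+o(1))m}$ values. This is a contradiction for large $m$.
\end{proof}

\section{Regularity in the translation}\label{sec.typical}

In this section we assume $d>0$. We work with a large subsystem of $B$. For small $r>0$, let $\cV$ consist of the minimal words $V$ that begin with $22$ and satisfy $\ell_V\le r$. Then $c_1r\le|\psi_V'|\le r$ with $c_1=c_1(N)>0$, and $\#\cV=r^{-d_B+o(1)}$. Let $B'\subset\psi_{22}(B)$ be the attractor of $\{\psi_V\}_{V\in\cV}$, and let $\nu$ be its uniform Bernoulli measure. Then
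$$Q(\nu,\de)\lesssim\de^{d'},\qquad\text{where }d'=\frac{\log\#\cV}{\log(1/c_1r)}\to d_B\ \text{ as }r\to0.$$

Let $\omega_{\beta,p}$ be the image of $\mu\times\nu$ under
$$\pi_{\beta,p}(x,y)=x-\frac{\beta y}{1+py}.$$
Note that $\pi_{\beta,p}(x,y)=\alpha$ exactly when $x=g(y)$ for $g=(\alpha,\beta,p)$. For a move $W$, let $\omega^W_{\beta,p}$ be the image of $\phi_U\mu\times\psi_V\nu$ under $\pi_{\beta,p}$. It is an affine image of $\omega_{\beta_W,p_W}$, with ratio $r_U$.

Absolute continuity of related convolutions is studied in \cite{ARW}. What we need is a bound that is uniform in the parameters.

\begin{proposition}\label{prop.sobolev}
If $r$ is small enough, there is $\eta>0$ such that the measures $\omega_{\beta,p}$ have densities bounded in the Sobolev space $H^\eta(\R)$, uniformly for $|\beta|\sim1$ and $p\in[0,1]$. In particular, the density depends continuously on $(\beta,p)$ in $L^2$.
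\end{proposition}
\begin{proof}
Apply Theorem \ref{thm.flat} with $s=d_B/2$ and $\e=d/4$, obtaining $j\ge8/d$ and a length $k_0$. Put $k=k_0+2j$. Take $r$ so small that
$$c_1r\ge r^{1+1/k},\qquad\#\cV\ge r^{-s},\qquad d_B-d'<\min\{d/4,1/(2k)\}.$$
Given a large frequency $R$, choose $\Delta=r^n$ with $R\sim\Delta^{-k-j}$, and write $T=\Delta^{-j}$. We omit the subscripts $\beta,p$. Proposition \ref{prop.upper} gives $Q(\omega,\de)\les\de^{d_A+d'-d}$, so $Q(\omega,\Delta^k)\lesssim\Delta^{k-1}$.

We have $\omega=\E\,\omega^W$, where $U\in\cU(\Delta^k)$ is distributed according to $\mu$, and $V$ is an independent concatenation of $k$ blocks, each uniform in $\cV^n$. Each $\omega^W$ is supported in an interval of length $O(\Delta^k)$. Let $I_W$ be the $\Delta^k$-neighborhood of that interval. Then $\E1_{I_W}\lesssim Q(\omega,\Delta^k)$ everywhere.

Let $P_R$ be a smooth Fourier projection to $|\xi|\sim R$. Since $R\Delta^k\sim T$, the function $P_R\omega^W$ has $L^2$ norm $O(\Delta^{10})$ outside $I_W$. By Cauchy--Schwarz and Plancherel,
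\begin{equation}\label{eq.cs}
\|P_R\omega\|_2^2\lesssim\Delta^{k-1}\int_{|\xi|\sim R}\E|\widehat\mu(r_U\xi)|^2\;\E|\widehat{\nu_{p_V}}(\beta_V\xi)|^2\,d\xi+\Delta^{20}.
\end{equation}
Here $\beta_V,p_V$ are the parameters of $g\circ\psi_V$, and $\nu_p$ is the image of $\nu$ under $y\mapsto y/(1+py)$.

Fix $\xi$ and condition on the last $2j$ blocks of $V$. This fixes $p_V$ up to $O(T^{-2})$, so we may freeze $p_V$ at the cost of an error $O(1/T)$ in the Fourier transform. Moreover, $\ln|\beta_V|$ is now a $(\Delta,s,k_0)$-sum, and $\Delta T\lesssim|\beta_V\xi|\lesssim T$. So $\beta_V\xi$ falls in a given unit interval with probability $\lesssim\Delta^{-1}T^{\e-1}$. By \eqref{eq.local},
$$\E|\widehat{\nu_{p_V}}(\beta_V\xi)|^2\lesssim\Delta^{-1}T^{\e-d'},\qquad\int_{|\xi|\sim R}|\widehat\mu(r_U\xi)|^2d\xi\lesssim\Delta^{-k}T^{1-d_A}.$$
Inserting these in \eqref{eq.cs} gives $\|P_R\omega\|_2^2\lesssim\Delta^{-2}T^{-d/2}\le\Delta^2\sim R^{-2/(k+j)}$. This is the Sobolev bound. Continuity in $L^2$ follows from weak continuity and Rellich's theorem.
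\end{proof}

\section{Proof of Theorems \ref{thm.cantor} and \ref{thm.general}}\label{sec.proof}

From now on $A$ and $N$ are as in Theorem \ref{thm.general}. In particular $N\ge8$. The convex hull of $B$ is $J_0=[e_-,e_+]$, where $e_+=\frac12(\sqrt{N^2+4N}-N)$ and $e_-=e_+/N$.

\subsection{A gap lemma with branching}
The following is a variant of the results in \cite{Ne,HKY}. We prove it directly, in order to reach $N=8$.

\begin{lemma}\label{lem.gap}
Let $g$ be a configuration with $|\beta|\le1$. If $A$ meets the interior of $g(J_0)$, then $A\cap g(B)$ is uncountable.
\end{lemma}
\begin{proof}
Step 1. (Geometry of $g(B)$) Call the intervals $X=g\psi_V(J_0)$ \emph{cylinders}, and the components of $\R\setminus g(B)$ \emph{gaps}. A cylinder has children $X_a=g\psi_{Va}(J_0)$, separated by gaps $G_1,\dots,G_{N-1}$. Let $L_a$ and $R_a$ be the convex hulls of $X_1\cup\dots\cup X_a$ and $X_{a+1}\cup\dots\cup X_N$.

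Put $\gamma=1-e_++e_-$ and $t=(1-\gamma)/\gamma$. For $N\ge8$,
$$e_+>0.89,\qquad e_-<0.113,\qquad\gamma<\min\{0.214,2/N\},\qquad t>3.67.$$
Up to an affine map, $X_a$ is the image of $a+J_0$ under $w\mapsto1/(w+p)$, for some $p\in[0,1]$. Hence
$$\frac{|X_a|}{|G_a|}=t\,\frac{a+1+e_-+p}{a+e_-+p},\qquad\frac{|X_{a+1}|}{|G_a|}=t\,\frac{a+e_++p}{a+1+e_++p},$$
$$\frac{|L_a|}{|G_a|}=\frac{a-\gamma}\gamma\cdot\frac{a+1+e_-+p}{1+e_-+p},\qquad\frac{|R_a|}{|G_a|}=\frac{N-a-\gamma}\gamma\cdot\frac{a+e_++p}{N+e_++p}.$$
The third ratio is smallest at $a=p=1$, where it exceeds $5.3$. The fourth is concave in $a$. It exceeds $6$ at $a=1$ and $a=N-2$, and exceeds $3.2$ at $a=N-1$. We obtain the following.
\begin{enumerate}
\item[(a)] Both children adjacent to $G_a$ are longer than $0.65t|G_a|>2|G_a|$.
\item[(b)] Both $L_a$ and $R_a$ are longer than $3|G_a|$. They are longer than $5|G_a|$ unless $G_a$ is the \emph{last} gap $G_{N-1}$.
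\item[(c)] $|X_{N-1}|,|X_N|\le2|G_{N-1}|/\gamma$, while $|X|\ge|L_{N-1}|\ge18|G_{N-1}|/\gamma$.
\end{enumerate}
Regard the unbounded gaps as being of the earliest generation. Suppose that $G\neq G_a$ is a gap of the same or an earlier generation. Then a child adjacent to $G_a$ lies between the two. If the generation is strictly earlier, then $L_a$ or $R_a$ lies between them. Note also that $0.65t>r_0^{-2}$ when $N\ge5r_0^{-2}$.
\medskip

Step 2. (Finding intersection points) Let $Z$ be the set of $z\in g(B)$ such that $A$ meets the interior of every cylinder containing $z$. It is a closed subset of $A\cap g(B)$.

Let $I$ be a basic interval which is not contained in the closure of a gap, and such that $A\cap I$ meets the interior of $g(J_0)$. We claim that $I\cap Z\neq\emptyset$. It suffices to show that if $A\cap I$ meets the interior of a cylinder, then it meets the interior of a child.

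If not, the interiors of two consecutive children $X_a,X_{a+1}$ lie in different components of $\R\setminus(A\cap I)$. These components are at distance at most $|G_a|$. They are not both unbounded, since $I\not\subset\overline{G_a}$. But the distance between two such components is at least $r_0$ times the length of the shorter one, and at least that length itself when $A=\cC$. This contradicts (a), and the claim follows. Taking $I=[0,1]$, which is longer than $g(J_0)$, we see that $Z\neq\emptyset$.
\medskip

Step 3. (No isolated points) Suppose that $z$ is isolated in $Z$. Let $I_k$ be the basic interval of generation $k$ containing $z$, and call the other basic intervals of generation $k$ inside $I_{k-1}$ its \emph{siblings}. A short basic interval that meets the interior of $g(J_0)$ has an endpoint there, and this endpoint is in $A$. So by Step 2, for large $k$ each sibling lies in the closure of a gap.

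We claim that this gap is eventually always the same gap $G$. Granting this, $A$ is contained in $\overline G$ near $z$, and $z$ is an endpoint of $G$. Then $A$ misses the interiors of small cylinders containing $z$, contrary to $z\in Z$. So $Z$ is perfect, and the lemma follows.

Suppose first that $N\ge5r_0^{-2}$. The siblings of $I_k$ and $I_{k+1}$ lie in $I_{k-1}$ and have length at least $r_0^2|I_{k-1}|$. By (a), two distinct gaps of that size are more than $|I_{k-1}|$ apart, for large $k$. This proves the claim.

Now let $A=\cC$. There is one sibling $S_k\subset\overline{G^k}$, of length $3^{-k}$. The distance from $S_k$ to $S_{k+1}$ is at most $\frac533^{-k}$, and their convex hull has length at least $\frac733^{-k}$. Suppose that $G^k\neq G^{k+1}$ for a large $k$. Then
$$\dist(G^k,G^{k+1})\le\tfrac533^{-k}\le\min\{\tfrac53|G^k|,\,5|G^{k+1}|\}.$$
By (a), $G^k$ is of strictly earlier generation than $G^{k+1}$. By (b), $G^{k+1}$ is a last gap, and $|G^{k+1}|<\frac533^{-k-1}$. So $G^{k+2}\neq G^{k+1}$. The same reasoning shows that $G^{k+2}$ is a last gap, within distance $\frac53|G^{k+1}|$ of $G^{k+1}$. By (a) it lies inside a child adjacent to $G^{k+1}$. Then (c) gives $|G^{k+2}|\le|G^{k+1}|/9<3^{-k-2}$, which is absurd.
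\end{proof}

\subsection{A recurrent set of configurations}
We now build a recurrent compact set, in the manner of \cite{MY}. Let $J'$ be the convex hull of those points of $B$ whose expansion begins with neither $(1,N)$ nor $(N,1)$. It lies in the interior of $J_0$ and contains $\psi_{22}(B)$. Fix a closed interval $J$ with $J'\subset\operatorname{int}J$ and $J\subset\operatorname{int}J_0$. Define the compact sets
\begin{align*}
\cK&=\{g\in\cG:\ r_0/4\le|\beta|\le1,\ A\cap g(J)\neq\emptyset\},\\
\cK'&=\{g\in\cG:\ r_0/2\le|\beta|\le1/2,\ A\cap g(J')\neq\emptyset\}.
\end{align*}
Then $\cK'$ lies in the interior of $\cK$ relative to $\cG$. Fix a compact neighborhood $\cK_1$ of $\cK'$ inside that interior.

\begin{lemma}\label{lem.recur}
If $A\cap g(B)$ is uncountable, then $g$ has two moves into $\cK'$ with disjoint words $U$. Moreover, there is a finite list of moves such that each $g\in\cK$ has two moves from the list into $\cK_1$, with disjoint words $U$.
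\end{lemma}
\begin{proof}
Unless the expansion of $y\in B$ eventually alternates between $1$ and $N$, it has arbitrarily long prefixes $V$ with $\psi_V^{-1}(y)\in J'$. So there are two points $x=g(y)\in A$ with this property. For each of them take a long such prefix, and then the shortest prefix $U$ of the code of $x$ for which $|\beta_W|\ge r_0/2$. These are the required moves. By Lemma \ref{lem.gap}, this applies to every $g\in\cK$. The same moves send a neighborhood of $g$ into $\cK_1$, and we conclude by compactness.
\end{proof}

Iterating the lemma shows that $\dimh(A\cap g(B))>0$ for $g\in\cK$. So $d>0$ by Proposition \ref{prop.upper}, and Section \ref{sec.typical} applies. Fix $0<s<d$, and take $r$ there so small that also $s<d_A+d'-1$. All constants below may depend on $r$, but not on $m$.

\begin{definition}
An \emph{$m$-move} of $g$ is a move $W$ with $g_W\in\cK_1$ and $C_2^{-1}2^{-m}\le r_U\le C_22^{-m}$, where $C_2$ is a large constant. We say that $g$ is \emph{$m$-rich} if it has at least $2^{sm}$ $m$-moves.
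\end{definition}

By concatenating moves from Lemma \ref{lem.recur}, every $g\in\cK$ has two $m$-moves with disjoint words $U$, for all large $m$. We next show that most translations have many more.

\begin{lemma}\label{lem.rich}
Let $P_m(\beta,p)$ be the set of $\alpha$ such that $(\alpha,\beta,p)$ is within $2^{-m}$ of $\cK$ and is not $m$-rich. Then its Lebesgue measure satisfies
$$\eta_m:=\sup_{\beta,p}|P_m(\beta,p)|\to0\qquad\text{as }m\to\infty.$$
\end{lemma}
\begin{proof}
Step 1. We first show that for each fixed move $W^0=(U^0,V^0)$,
\begin{equation}\label{eq.poor}
\sup_{\beta,p}\omega_{\beta,p}^{W^0}(P_m(\beta,p))\to0.
\end{equation}
Extend $V^0$ by words of $\cV$ until $\ell_V\le2^{-m}$. For each resulting $V$, extend $U^0$ until $|\beta_W|\ge r_0/2$. For large $m$ this gives a convex combination $\omega^{W^0}=\sum_Ww_W\omega^W$, with $r_U\sim2^{-m}$ and $w_W\lesssim_{W^0}2^{-m(d_A+d')}$. Proposition \ref{prop.sobolev} gives $\|\omega^W\|_2\lesssim2^{m/2}$.

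If $\alpha\in\supp\omega^W$, then $A$ meets $g_W(B')\subset g_W(J')$. So $W$ is an $m$-move of $g=(\alpha,\beta,p)$, provided that $C_2$ is large in terms of $r$. Thus each point of $P_m=P_m(\beta,p)$ lies in fewer than $2^{sm}$ of these supports. Two applications of Cauchy--Schwarz give
$$\omega^{W^0}(P_m)^2\lesssim2^m\sum_Ww_W|P_m\cap\supp\omega^W|\lesssim_{W^0}2^{m(1+s-d_A-d')}.$$
This proves \eqref{eq.poor}.
\medskip

Step 2. Suppose the lemma fails. Along a subsequence we then have $(\beta_m,p_m)\to(\beta,p)$, with the indicators of $P_m(\beta_m,p_m)$ converging weakly in $L^2$ to a nonzero function $F\ge0$. It is supported in $K=\{\alpha:(\alpha,\beta,p)\in\cK\}$. By \eqref{eq.poor} and the $L^2$ continuity in Proposition \ref{prop.sobolev}, we have $\int F\,d\omega^W_{\beta,p}=0$ for every move $W$. So $F$ vanishes almost everywhere on the set $E$ where at least one of these countably many densities is positive.

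Let $\alpha\in K$, let $n$ be large, and let $W$ be an $n$-move of $(\alpha,\beta,p)$. The probability measure $\omega^W_{\beta,p}$ is supported within $O(2^{-n})$ of $\alpha$, and has $L^2$ norm $O(2^{n/2})$. Its density is therefore positive on a set of measure $\gtrsim2^{-n}$. It follows that $K\setminus E$ has no Lebesgue density points. Hence $F=0$ almost everywhere, a contradiction.
\end{proof}

\subsection{The lower bound}
The next proposition is the main point of the paper. Its mechanism is related to the principle that an expanding interval map can have entropy equal to its Lyapunov exponent only for absolutely continuous measures \cite{Le}.

\begin{proposition}\label{prop.lower}
For every $g\in\cK$ we have $\dimh(A\cap g(B))\ge d$.
\end{proposition}
\begin{proof}
Step 1. (A rule that reads $m$ digits) Let $m$ be large. Tile $\R^2\times[0,1]$ by closed cubes of side $c_22^{-m}$, and keep those that meet $\cK$. By \eqref{eq.move}, an $m$-move of a point of a cube is $O(2^m)$-Lipschitz on that cube. So if the dyadic constant $c_2$ is small, such a move sends the entire cube into $\cK$.

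Call a cube $q$ \emph{good} if it contains an $m$-rich configuration, and \emph{bad} otherwise. For each $q$ choose a set $\cS(q)$ of $m$-moves of one of its points, with pairwise disjoint words $U$, such that
$$\#\cS(q)\ge2\ \text{ always},\qquad\#\cS(q)\gtrsim2^{sm}\ \text{ if }q\text{ is good}.$$
For a good cube this is possible because, by (F2) and (F3), the basic interval of one $m$-move meets those of only $O(1)$ others.

Put $g_0=g$. Given $g_i\in\cK$, let $q_i$ be the first cube containing it, in some fixed order. Choose $W_i$ uniformly from $\cS(q_i)$, and let $g_{i+1}=(g_i)_{W_i}\in\cK$. By (F3), the words $U_0U_1\cdots$ code a random point $x\in A\cap g(B)$.
\medskip

Step 2. (Stationary limits) For one realization of $(g_i,q_i,W_i)_{i\ge0}$, consider a weak limit of its empirical measures under the shift, extended to negative times. This is a stationary path carrying labels $q_i$, with $g_i\in q_i$.

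For almost every realization, every such limit has the following property: given $\cF_0$ and $q_0$, the move $W_0$ is uniform on $\cS(q_0)$. Indeed, fix a move $W$ and a continuous function $f$. Along the original process, the products
$$f(g_i,q_i,W_{i-1},\dots,W_{i-l})\Big(1_{\{W_i=W\}}-\frac{1_{\cS(q_i)}(W)}{\#\cS(q_i)}\Big)$$
are bounded martingale differences. Their averages tend to zero almost surely, simultaneously for all $l$, all $W$ and a countable dense family of $f$.
\medskip

Step 3. (Bad cubes are rare) Fix such a limit. It satisfies the branching condition with probability one. Also $H(W_0\mid\cF_0)\ge H(W_0\mid\cF_0,q_0)=H(W_0\mid q_0)$. Theorem \ref{thm.entropy} and Remark \ref{rem.erg} give
$$H(W_0\mid q_0)+\chi\le H(W_0\mid\beta_0,p_0)\le H(q_0\mid\beta_0,p_0)+H(W_0\mid q_0).$$
Therefore
\begin{equation}\label{eq.key}
H(q_0\mid\beta_0,p_0)\ge\chi\ge m-O(1).
\end{equation}

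For each $(\beta,p)$, the line $\R\times\{(\beta,p)\}$ meets $O(2^m)$ cubes. Each bad one cuts out an interval of length $c_22^{-m}$ contained in $P_m(\beta,p)$. So only $O(\eta_m2^m)$ of them are bad, and
$$H(q_0\mid\beta_0,p_0)\le m+O(1)-\PP(q_0\text{ is bad})\log(1/\eta_m).$$
Comparing with \eqref{eq.key}, we get $\PP(q_0\text{ is bad})\le\e_m:=C/\log(1/\eta_m)$. By Lemma \ref{lem.rich}, $\e_m\to0$. As this holds for every limit, the original process almost surely visits bad cubes with upper frequency at most $\e_m$.
\medskip

Step 4. (Mass distribution) Different choices lead to disjoint basic intervals. So the law of $x$ gives the basic interval of $U_0\cdots U_{n-1}$ the mass $\prod_{i<n}(\#\cS(q_i))^{-1}$. This interval has length at least $(C_2^{-1}2^{-m})^n$, and its distance from the rest of $A$ is at least a constant times its length. By Step 3, the lower local dimension of the law of $x$ is almost surely at least
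$$(1-\e_m)\frac{sm-O(1)}{m+O(1)}.$$
This is a lower bound for $\dimh(A\cap g(B))$. Let $m\to\infty$, and then $s\to d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.general}]
An affine map $g$ is a configuration with $p=0$. Since $d>0$, Proposition \ref{prop.upper} shows that $A\cap g(B)$ has upper box dimension at most $d$.

Cover $g(B)$ by finitely many intervals $g\psi_V(J_0)$ with $|(g\psi_V)'(0)|\le1$. If $A\cap g(B)$ is infinite, then $A$ meets the interior of one of them. So $A\cap g(B)$ is uncountable, by Lemma \ref{lem.gap}. Lemma \ref{lem.recur} then provides a move with $g_W\in\cK$. Thus $A\cap g(B)$ contains a similar copy of $A\cap g_W(B)$, which has Hausdorff dimension at least $d$ by Proposition \ref{prop.lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cantor}]
The point $1/3\in\cC$ lies in the interior of $J_0$. So $\cC\cap F_N$ is infinite by Lemma \ref{lem.gap}, and Theorem \ref{thm.general} applies with $g$ the identity.
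\end{proof}

\begin{thebibliography}{ARW}

\bibitem[ARW]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem[Au]{Au} T. Austin, \emph{A new dynamical proof of the Shmerkin--Wu theorem}, J. Mod. Dyn. 18 (2022).

\bibitem[Bo]{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).

\bibitem[BD]{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).

\bibitem[BFS]{BFS} R. Broderick, L. Fishman and D. Simmons, \emph{Quantitative results using variants of Schmidt's game: dimension bounds, arithmetic progressions, and more}, Acta Arith. 188 (2019); arXiv:1703.09015.

\bibitem[DO]{DO} C. Demeter and W. O'Regan, \emph{Incidence estimates for quasi-product sets and applications}, arXiv:2511.15899.

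\bibitem[EFS]{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. 21 (2011).

\bibitem[Fa]{Fa} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem[Fu]{Fu} H. Furstenberg, \emph{Intersections of Cantor sets and transversality of semigroups}, in Problems in Analysis, Princeton Univ. Press, 1970.

\bibitem[Ha]{Ha} J. Hawkes, \emph{Some algebraic properties of small sets}, Quart. J. Math. Oxford 26 (1975).

\bibitem[He]{He} D. Hensley, \emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}, J. Number Theory 40 (1992).

\bibitem[HKY]{HKY} B. Hunt, I. Kan and J. Yorke, \emph{When Cantor sets intersect thickly}, Trans. Amer. Math. Soc. 339 (1993).

\bibitem[KW]{KW} D. Kleinbock and B. Weiss, \emph{Badly approximable vectors on fractals}, Israel J. Math. 149 (2005).

\bibitem[KTV]{KTV} S. Kristensen, R. Thorn and S. Velani, \emph{Diophantine approximation and badly approximable sets}, Adv. Math. 203 (2006).

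\bibitem[Le]{Le} F. Ledrappier, \emph{Some properties of absolutely continuous invariant measures on an interval}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[MY]{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).

\bibitem[Ne]{Ne} S. Newhouse, \emph{The abundance of wild hyperbolic sets and nonsmooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES 50 (1979).

\bibitem[Sh]{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).

\bibitem[SU]{SU} P. Shmerkin and S. Usuki, \emph{Markov-driven self-similar measures and non-homogeneous slicing}, arXiv:2611.00962.

\bibitem[WW]{WW} H. Wang and S. Wu, \emph{Two-ends Furstenberg estimates in the plane}, preprint, 2025.

\bibitem[Wu]{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019).

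\end{thebibliography}
\end{document}
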